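# A Constant Approximation for Colorful k-Median and k-Means

Claude

*Autonomous unpublished manuscript*

**Abstract.** In colorful k-median, the clients are divided into c colors. We must open at most k facilities and serve a prescribed number of clients of each color, at minimum total distance. For c ≥ 2, the known polynomial-time constant-factor algorithms either open extra facilities or serve too few clients. For every fixed c, we give a randomized polynomial-time algorithm that violates no constraint and whose approximation ratio is an absolute constant. It also handles k-means and any fixed number of polynomially bounded knapsack constraints. As a by-product, we improve the ratio for colorful supplier under a linear matroid from O(2^c) to an absolute constant.

## 1. Introduction

Let $F$ be a set of facilities and $C=C_1\sqcup\dots\sqcup C_c$ a set of clients, with a metric $d$ on $F\sqcup C$. Distinct points may be co-located. Color $\ell$ has an integer requirement $1\le m_\ell\le|C_\ell|$. For a positive integer $z$ and a nonempty $S\subseteq F$, let

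$$\operatorname{cost}(S)=\sum_{\ell=1}^c\ \min_{J\subseteq C_\ell,\ |J|=m_\ell}\ \sum_{j\in J}d(j,S)^z .$$

*Colorful k-median* ($z=1$) and *colorful k-means* ($z=2$) ask to minimize this cost subject to $|S|\le k$. They are also called clustering with fair outliers.

If $c$ is unbounded, no finite ratio is possible unless P = NP. Indeed, deciding whether the optimum is zero encodes Set Cover, with one location per set and one color per element. We therefore fix $c$.

### Previous results

For one color, Chen [9] gave the first constant approximation for k-median. Krishnaswamy, Li and Sandeep [14] obtained $7.081+\varepsilon$ for k-median and $53.002+\varepsilon$ for k-means. Gupta, Moseley and Zhou [11] improved the former to $6.994+\varepsilon$.

For two or more colors, the constant-factor results for k-median relax either a constraint or the running time.

| Source | Ratio | Relaxation |
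|---|---|---|
| Gupta, Moseley, Zhou [11] | $6.387$ | opens $k+O(c)$ facilities |
| Almanza et al. [3] | $O(1)$ | outlier bounds exceeded by a factor $3k+2$ |
| Dabas, Khuller, Rivkin [10] | $4(1+c/\varepsilon)$ | outlier bounds exceeded by a factor $c+\varepsilon$ |
| Agrawal, Inamdar, Saurabh, Xue [1] | $1+2/e+\varepsilon$ | FPT time in $k$ and the number of outliers |

To my knowledge, no true polynomial-time constant approximation was known, even for two colors. Such algorithms do exist for the k-center objective, in the plane [6] and in general metrics [4, 13].

### New results

**Theorem 1.** For every fixed $c$, colorful k-median and colorful k-means have randomized polynomial-time approximation algorithms whose ratio is an absolute constant. The algorithms open at most $k$ facilities and meet every requirement.

This follows from a more general statement.

**Theorem 2.** Fix $c,z,q$. Suppose the facilities have integer weights $\omega_1,\dots,\omega_q$ given in unary, and a rational weight $\omega_0$ given in binary. A randomized polynomial-time algorithm outputs a list of facility sets with the following property. For each nonempty $O\subseteq F$, with high probability the list contains a set $S$ satisfying

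$$\omega_i(S)=\omega_i(O)\quad(1\le i\le q),\qquad \omega_0(S)\le\omega_0(O),$$

$$\operatorname{cost}(S)\le 12\cdot4000^{2z}\operatorname{cost}(O).$$

For Theorem 1, take $\omega_1\equiv1$ and return the cheapest listed set of size at most $k$. Theorem 2 also allows any fixed number of unary packing, covering or equality constraints on the facilities, together with either one arbitrary knapsack constraint or opening costs. Overlapping colors reduce to disjoint ones by guessing how many clients of each membership pattern are served.

In *colorful matroid supplier*, the open facilities must be independent in a matroid, and we minimize the largest distance of a served client. Anegg, Vargas Koch and Zenklusen [5] gave an $O(2^c)$-approximation for linear matroids, and left open whether a dependence on $c$ is necessary.

**Theorem 3.** For every fixed $c$, colorful supplier under an explicitly represented linear matroid has a randomized polynomial-time $189$-approximation.

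I have not optimized the constants. The degree of the running time in Theorem 2 grows exponentially with $c$.

### Method and credits

We adapt a clustering step of Bandyapadhyay, Inamdar, Pai and Varadarajan [6] for colorful k-center. They choose separated pivots, give each pivot a private ball of facilities, and attach nearby clients to it regardless of color. Once coverage is a sum over disjoint regions, the color totals are small integers that can be prescribed exactly. They prescribe such totals by exact matching for separated instances in the plane, and we do so by dynamic programming.

Two obstacles arise for k-median.

1. The regions must preserve every color's coverage by an unknown *integral* solution. We achieve this by choosing pivots at random, rather than in the order given by an LP (Sections 2 and 3).
2. There are $\Theta(\log n)$ distance scales, so prescribing all totals takes quasi-polynomial time. Prescribing one weighted sum fails, because a surplus at one scale can hide a deficit at another. We arrange that a large change in a total, in either direction, certifies that the color is already served. This lets us prune the dynamic program to polynomial size (Sections 4–6).

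The random pivot rule is a weighted form of that of Ailon, Charikar and Newman [2]. Lemma 5 uses Blackwell's approachability potential [7], and guesses large gains in the spirit of [13]. Partitions that do not depend on the solution appear in [5, 12]. The proof of Theorem 2 is self-contained.

**Conventions.** Let $n\ge2$ bound $|F|+2|C|$ and the total absolute unary weight. Hidden constants may depend on $c,z,q$. We write $x_+=\max(x,0)$, coordinatewise for vectors. To *guess* a value is to try all possibilities or to choose one uniformly at random.

## 2. Random pivoting

Let $G$ be a graph on a set $V$ of at most $n$ vertices, with closed neighborhoods $N[\cdot]$. A *pivoting* starts with $U=V$ and repeats the following step until $U$ is empty:

> Choose a pivot $p\in U$. Let $A_p=N[p]\cap U$, set $\pi(v)=p$ for all $v\in A_p$, and remove $A_p$ from $U$.

The pivots are pairwise nonadjacent. Put $A_p=\emptyset$ if $p$ is not a pivot.

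Fix $K\subseteq V$. A step with $p\in K$ *gains* $A_p\setminus K$. A step with $p\notin K$ *loses* $A_p\cap K$. For any weights $w\ge0$,

$$w(\pi^{-1}(K))=w(K)+w(\text{gained})-w(\text{lost}).\tag{1}$$

A step is *$w$-random* if $p$ is drawn from $U$ with probability proportional to $w$. If $w(U)=0$, the choice is arbitrary.

**Lemma 4.** In a sequence of $w$-random steps, up to any stopping time, the expected weights gained and lost are equal. In particular, a $w$-random pivoting has $\mathbb E\,w(\pi^{-1}(K))=w(K)$ for every $K$.

*Proof.* Given $U$, both expectations for the next step equal $\sum w(u)w(v)/w(U)$, summed over edges $uv$ with $u\in U\cap K$ and $v\in U\setminus K$. Both vanish if $w(U)=0$. So gain minus loss is a martingale with at most $n$ steps. ∎

We also use the following fact. If $\xi$ is an integer-valued random variable with $\mathbb E\xi=0$ and $\xi\le B$, then

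$$\Pr[\xi\ge0]\ge 1/(B+1).\tag{2}$$

This holds because $0\le B\Pr[\xi\ge0]-\Pr[\xi<0]$.

**Lemma 5.** Fix a rational $\theta\in(0,1)$. Let $w_1,\dots,w_c$ be nonnegative integer weights on $V$, each of total at most $n$. One can sample a pivoting in polynomial time so that, for each $K\subseteq V$, with probability $n^{-O(1)}$,

$$w_\ell(\pi^{-1}(K))\ge w_\ell(K)-\theta\,w_\ell(N[K]\setminus K)\qquad\text{for all }\ell.$$

*Proof.* We first describe a process that knows $K$. Let $b_\ell=\max\{1,w_\ell(N[K]\setminus K)\}$, and measure gains and losses by the vectors $g(v)=(w_\ell(v)/b_\ell)_\ell$. Gained vertices lie in $N[K]\setminus K$, so the total gain has $1$-norm at most $c$. Set

$$\varepsilon=\frac{\theta^2}{4c},\qquad \beta=\frac{\theta^2\varepsilon^2}{144c}.$$

*Opening.* While some available pivot would gain a vector of $1$-norm at least $\beta$, choose it. There are at most $c/\beta$ such steps, and they lose nothing. Every later step gains less than $\beta$, because $U$ only shrinks.

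*Phases.* Let $y$ be the total loss minus the total gain so far, and let $x=y_+$. After the opening, $x=0$. We maintain $\|x\|_2\le\theta$.

Let $\lambda_\ell$ be the least multiple of $\varepsilon$ strictly greater than $x_\ell$, so that $\varepsilon\le\lambda_\ell\le2$. A phase makes $(\lambda\cdot g)$-random steps until its gain has $1$-norm at least $\beta$ or $U$ is empty. There are at most $c/\beta+1\le2c/\beta$ phases.

Let $u$ and $v$ be the gain and loss vectors of a phase. Then $\|u\|_1\le2\beta$. By Lemma 4, $\lambda\cdot(u-v)$ has mean zero. It is an integer multiple of $\varepsilon/\prod_\ell b_\ell$ and is at most $4\beta$. So by (2), given the past, $\lambda\cdot v\le\lambda\cdot u$ holds with probability $n^{-O(1)}$.

Suppose this holds in every phase. Then

$$\|v\|_1\le4\beta/\varepsilon,\qquad x\cdot v\le\lambda\cdot v\le\lambda\cdot u\le x\cdot u+\varepsilon\|u\|_1 .$$

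Consequently,

$$\|(y+v-u)_+\|_2^2\le\|x+v-u\|_2^2\le\|x\|_2^2+2\varepsilon\|u\|_1+36\beta^2/\varepsilon^2 .$$

Summing over the phases so far bounds the left side by $2\varepsilon c+72c\beta/\varepsilon^2=\theta^2$. This maintains the invariant.

At the end, the net loss in $w_\ell$ is at most $\theta b_\ell$. If $w_\ell(N[K]\setminus K)=0$, the net loss is an integer less than $1$, and so is at most $0$. Now (1) gives the claimed inequality.

Finally, the process uses $K$ only through the numbers $b_\ell$, the opening pivots, and the vector $\lambda$ and length of each phase. These are $O(1)$ values from polynomial ranges. The algorithm guesses them independently, and completes the pivoting arbitrarily if they are inconsistent. The guesses agree with the process above with probability $n^{-O(1)}$, whatever its random choices. ∎

## 3. One distance scale

Let $\Omega\supseteq F$ be a metric space with at most $n$ points. A partition of $\Omega$ into *cells* is *$r$-bounded* if each cell has diameter at most $r$. For $T\subseteq\Omega\setminus F$ and $S\subseteq F$, define:

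- $\operatorname{near}(T,r,S)$, the number of points of $T$ within distance $r$ of $S$;
- $\operatorname{hit}(T,\mathcal P,S)$, the number of points of $T$ in cells of $\mathcal P$ that meet $S$.

If $\mathcal P$ is $r$-bounded, then $\operatorname{hit}(T,\mathcal P,S)\le\operatorname{near}(T,r,S)$.

A partition $\mathcal Q$ is a *$T$-coarsening* of $\mathcal P$ if points outside $T$ that share a cell of $\mathcal P$ also share a cell of $\mathcal Q$. Such a step cannot decrease $\operatorname{hit}(T',\cdot,S)$ when $T'$ is disjoint from $T$.

Throughout this section, $\mathcal P$ is $r$-bounded and $O\subseteq F$ is arbitrary. All sampling takes polynomial time and does not use $O$.

**The basic step.** The *cell graph* $H$ joins two cells of $\mathcal P$ when their distance is at most $r$. Points whose cells are at $H$-distance at most $s$ are within distance $(2s+1)r$ of each other.

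Take a pivoting of the square $H^2$. The *ball* $B_p$ of a pivot $p$ is its closed neighborhood in $H$. The balls are pairwise disjoint. For a cell $Q$, let $\operatorname{home}(Q)=p$ if $Q\in B_p$, and let $\operatorname{home}(Q)=\pi(Q)$ if $Q$ is in no ball.

Create one new cell per pivot. Send the points of $Q\cap T$ to the new cell $\pi(Q)$, and the other points of $Q$ to the new cell $\operatorname{home}(Q)$. The result is a $9r$-bounded $T$-coarsening. This is the clustering step of [6], applied to cells.

Let $K$ be the set of cells within $H$-distance $1$ of a cell meeting $O$. Every point within distance $r$ of $O$ lies in a cell of $K$. If a pivot $p$ belongs to $K$, then $B_p$ contains a cell meeting $O$, so the new cell $p$ meets $O$. Hence, with $w(Q)=|Q\cap T|$,

$$w(K)\ge\operatorname{near}(T,r,O),\qquad \operatorname{hit}(T,\mathcal Q,O)\ge w(\pi^{-1}(K)).\tag{3}$$

The same inequalities hold for each subset of $T$. A $w$-random pivoting and Lemma 4 give the following.

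**Lemma 6.** One can sample a $9r$-bounded $T$-coarsening $\mathcal Q$ with
$$\mathbb E\operatorname{hit}(T,\mathcal Q,O)\ge\operatorname{near}(T,r,O).$$

The next lemma preserves all colors at once, with no loss.

**Lemma 7.** Let $T=T_1\sqcup\dots\sqcup T_c$. One can sample a $189r$-bounded $T$-coarsening $\mathcal Q$ such that, with probability $n^{-O(1)}$,

$$\operatorname{hit}(T_\ell,\mathcal Q,O)\ge\operatorname{near}(T_\ell,r,O)\qquad\text{for all }\ell.$$

*Proof.* Let $w_\ell$ count points of $T_\ell$, and put

$$\theta=\frac1{32c^3},\qquad \nu_\ell=\operatorname{near}(T_\ell,r,O),\qquad \Delta_\ell=\operatorname{near}(T_\ell,9r,O)-\nu_\ell .$$

*First stage.* Apply the basic step with the pivoting of Lemma 5, obtaining a $9r$-bounded partition $\mathcal P'$. Points in the cells of $N_{H^2}[K]\setminus K$ have distance in $(r,7r]$ from $O$. By (3), with probability $n^{-O(1)}$,

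$$\operatorname{hit}(T_\ell,\mathcal P',O)\ge\nu_\ell-\theta\Delta_\ell\qquad\text{for all }\ell.\tag{4}$$

*Second stage.* Let $H'$ be the cell graph of $\mathcal P'$ at radius $9r$. For each $\ell$, take an independent $w_\ell$-random pivoting $\pi_\ell$ of $(H')^2$, with sets $A_p^\ell$ and balls $B_p^\ell$. Create a group $(\ell,p)$, centered at $p$, for each pivot $p$ of $\pi_\ell$.

Each cell $Q$ of $\mathcal P'$ independently and uniformly chooses one of $2c$ roles.

- With role $(\ell,\text{cluster})$, it joins group $(\ell,\pi_\ell(Q))$.
- With role $(\ell,\text{ball})$, it joins group $(\ell,p)$ if $Q\in B_p^\ell$. If there is no such $p$, it forms a group by itself.

For each $\ell$, we then guess either nothing, or a pivot $p$ and a cell $Q\in B_p^\ell$. In the latter case we *transfer* the $T_\ell$-points of $A_p^\ell$ to the group that $Q$ joined.

The nonempty groups form $\mathcal Q$. Each group draws its points from cells within $H'$-distance $5$ of its center. So $\mathcal Q$ is a $T$-coarsening whose cells have diameter at most $21\cdot9r=189r$.

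*Analysis.* Let $\mathcal O$ be the set of cells of $\mathcal P'$ meeting $O$, and let $K'=N_{H'}[\mathcal O]$. By Lemma 4 and (2), with probability at least $(n+1)^{-c}$ we have $w_\ell(\pi_\ell^{-1}(K'))\ge w_\ell(K')$ for all $\ell$. Assume this and (4).

Fix $\ell$. For each pivot $p\in K'$ of $\pi_\ell$, choose $Q_p\in B_p^\ell\cap\mathcal O$ and put $y_p=w_\ell(A_p^\ell\setminus\mathcal O)$. Then

$$Y:=\sum_p y_p\ge w_\ell(K')-w_\ell(\mathcal O).$$

We aim for $\operatorname{hit}(T_\ell,\mathcal Q,O)\ge w_\ell(\mathcal O)+\theta Y$. If $Y=0$, this holds with no transfer. If some $y_p>\theta Y$, the transfer specified by $(p,Q_p)$ achieves it.

Otherwise make no transfer for color $\ell$. If $Q_p$ has role $(\ell,\text{ball})$, let $\xi_p$ be the $w_\ell$-weight of the cells of $A_p^\ell\setminus\mathcal O$ with role $(\ell,\text{cluster})$. If it does not, let $\xi_p=0$. With $\xi=\sum_p\xi_p$, the number of hit points of $T_\ell$ is at least $w_\ell(\mathcal O)+\xi$.

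The variables $\xi_p$ depend on disjoint sets of cells, so they are independent. They lie in $[0,\theta Y]$, and $\mathbb E\xi=Y/(4c^2)\ge 2\theta Y$. Thus $\operatorname{Var}\xi\le\theta Y\,\mathbb E\xi$, and Chebyshev's inequality gives

$$\Pr[\xi<\theta Y]\le\frac{4\theta Y}{\mathbb E\xi}=\frac1{2c}.$$

So with probability at least $1/2$ the roles work for all colors, and with probability $n^{-O(1)}$ the transfers are guessed correctly. In that case,

$$\begin{aligned}\operatorname{hit}(T_\ell,\mathcal Q,O)&\ge(1-\theta)w_\ell(\mathcal O)+\theta w_\ell(K')\\&\ge(1-\theta)(\nu_\ell-\theta\Delta_\ell)+\theta(\nu_\ell+\Delta_\ell)\ge\nu_\ell.\qquad∎\end{aligned}$$

The last construction has a guarantee for *every* facility set, including sets chosen after the partition. A drop in the hit count forces an equally large gain in true coverage.

**Lemma 8.** One can sample a $21r$-bounded $T$-coarsening $\mathcal Q$ such that

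$$\mathbb E\operatorname{hit}(T,\mathcal Q,O)\ge3\operatorname{near}(T,r,O)-2\operatorname{near}(T,11r,O),\tag{5}$$

and, for every outcome and every $S\subseteq F$,

$$\operatorname{near}(T,7r,S)\ge2\operatorname{hit}(T,\mathcal P,S)-\operatorname{hit}(T,\mathcal Q,S).\tag{6}$$

*Proof.* Let $w(Q)=|Q\cap T|$, and take a $w$-random pivoting of $H^2$. Call a pivot $p$ *light* if $w(A_p)\le w(B_p)$, and *heavy* otherwise. Put

$$I_p=\{Q\in B_p:\pi(Q)\text{ is heavy}\}.$$

If $p$ is heavy or $I_p=\emptyset$, set $\sigma(p)=p$. Otherwise draw $Q\in I_p$ with probability proportional to $w$ (arbitrarily if $w(I_p)=0$), and set $\sigma(p)=\pi(Q)$. Then $\sigma\circ\sigma=\sigma$, and $\sigma(p)$ is within $H$-distance $3$ of $p$.

Define $\pi'(Q)=\sigma(p)$ if $Q\in I_p$, and $\pi'(Q)=\pi(Q)$ if $Q$ lies in no $I_p$. Send the points of $Q\cap T$ to the new cell $\sigma(\pi'(Q))$. Send the other points of $Q$ to the new cell $\sigma(\operatorname{home}(Q))$. Both pivots are within $H$-distance $5$ of $Q$, so the result is a $21r$-bounded $T$-coarsening.

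*Proof of (5).* Condition on the pivoting. If $p$ is light, then $(\pi')^{-1}(p)=A_p$. If $p$ is heavy, then $(\pi')^{-1}(p)$ consists of:

- the cells of $A_p$ that lie in no ball;
- the sets $I_{p'}$ with $p'$ light and $\sigma(p')=p$, where each light $p'$ contributes expected weight $w(I_{p'}\cap A_p)$;
- the set $I_p$, of weight at most $w(B_p)<w(A_p)$.

In both cases the expected weight is at most $2w(A_p)$. Lemma 4, applied to the set $\{p\}$, therefore gives $\mathbb E\,w((\pi')^{-1}(p))\le2w(p)$ for every cell $p$.

If $\pi'(Q)\in K$, then the $T$-points of $Q$ are hit by $O$, since all facilities of $B_{\pi'(Q)}$ go to the same new cell. If $Q\in K$ and $p=\pi'(Q)\notin K$, then $p$ is within $H$-distance $4$ of $Q$. The points of such a cell $p$ have distance in $(r,11r]$ from $O$. Hence the expected number of unhit $T$-points in cells of $K$ is at most

$$2\bigl(\operatorname{near}(T,11r,O)-\operatorname{near}(T,r,O)\bigr).$$

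Together with $w(K)\ge\operatorname{near}(T,r,O)$, this proves (5).

*Proof of (6).* Suppose $Q$ meets $S$ but the new cell $\sigma(\pi'(Q))$ does not. Then $\sigma(\pi'(Q))\ne\sigma(\operatorname{home}(Q))$. So $Q$ lies in a ball but in none of the sets $I_{p'}$, and therefore $p=\pi'(Q)=\pi(Q)$ is light.

The new cell $\sigma(p)$ contains all facilities of $B_p$, so no cell of $B_p$ meets $S$. Also, the cells of $B_p$ are within $H$-distance $3$ of $Q$, so their points are within distance $7r$ of $S$. Summing over the distinct pivots $p$ that arise in this way gives

$$\begin{aligned}\operatorname{hit}(T,\mathcal P,S)-\operatorname{hit}(T,\mathcal Q,S)&\le\sum_p w(A_p)\le\sum_p w(B_p)\\&\le\operatorname{near}(T,7r,S)-\operatorname{hit}(T,\mathcal P,S).\qquad∎\end{aligned}$$

## 4. All distance scales

Fix the set $O$ of Theorem 2. Let $\Gamma=4000$ and $\gamma=\Gamma^z$. Let $L=O(\log n)$ be the least integer with $\Gamma^{L-1}\ge n$.

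Let $\rho_\ell$ be the $m_\ell$-th smallest distance from a client of $C_\ell$ to $O$. Suppose we are given $R>0$ with $R\ge\max_\ell\rho_\ell$; it is chosen in Section 7. Rescale distances so that $R=\Gamma^{L-1}$. For each $\ell$, guess the least integer $t_\ell\ge0$ with $\Gamma^{t_\ell}\ge\rho_\ell$. Then $t_\ell\le L-1$.

For $i\ge0$, define the *true deficits* and their weighted sum by

$$e_{\ell,i}(S)=\bigl(m_\ell-\operatorname{near}(C_\ell,\Gamma^i,S)\bigr)_+,\qquad \Phi(S)=n+\sum_\ell\sum_{i\ge0}\gamma^ie_{\ell,i}(S).$$

The deficit $e_{\ell,i}(S)$ is nonincreasing in $i$, and $e_{\ell,i}(O)>0$ exactly when $i<t_\ell$.

A served client at distance $x$ contributes $\sum_{i\ge0:\,\Gamma^i<x}\gamma^i$ to the double sum. This is $0$ if $x\le1$, and lies in $[x^z/\gamma,\,2x^z]$ otherwise. Thus

$$\operatorname{cost}(S)\le\gamma\,\Phi(S),\qquad W:=\Phi(O)\le R^z+2\operatorname{cost}(O).\tag{7}$$

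The number $W$ is an integer with $n\le W\le n^{O(1)}$, and we guess it. Put $e_{\ell,i}(O)=m_\ell$ for $i<0$. Then

$$\sum_\ell\sum_{i\in\mathbb Z}\gamma^ie_{\ell,i}(O)\le W.\tag{8}$$

**The hierarchy.** Give each client a co-located copy, its *shadow*. Let $\tilde C_\ell$ be the shadows of $C_\ell$, and let $\Omega$ consist of all facilities, clients and shadows. The clients will measure cost, and the shadows will guide the pruning.

Let $\mathcal P_0$ be the partition into singletons. For $i=1,\dots,L$, obtain $\mathcal P_i$ from $\mathcal P_{i-1}$ in two steps. Call $i$ *critical* if $i\in\{t_\ell,t_\ell+1\}$ for some $\ell$.

1. If $i$ is critical, apply Lemma 7 to $C_1,\dots,C_c$. Otherwise apply Lemma 6 to $T=\bigcup_{\ell:\,t_\ell>i}C_\ell$. In both cases use $r=\Gamma^{i-1}$.
2. Apply Lemma 8 with $r=189\,\Gamma^{i-1}$ to $T=\tilde C_\ell$, where $\ell\equiv i\pmod c$.

Since $21\cdot189\le\Gamma$, the partition $\mathcal P_i$ is $\Gamma^i$-bounded. Define the signed deficits and their prefix sums:

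$$D_{\ell,i}(S)=m_\ell-\operatorname{hit}(C_\ell,\mathcal P_i,S),\qquad M_{\ell,i}(S)=\sum_{0\le j<i}\gamma^jD_{\ell,j}(S),$$

$$\tilde D_{\ell,i}(S)=m_\ell-\operatorname{hit}(\tilde C_\ell,\mathcal P_i,S),\qquad \tilde M_{\ell,i}(S)=\sum_{0\le j<i}\gamma^j\tilde D_{\ell,j}(S).$$

For every $S$ we have $D_{\ell,0}(S)=\tilde D_{\ell,0}(S)=m_\ell$, and

$$e_{\ell,i}(S)\le D_{\ell,i}(S)_+,\qquad e_{\ell,i}(S)\le\tilde D_{\ell,i}(S)_+ .\tag{9}$$

Call a level $i\ge1$ *regular* for $(S,\ell)$ if

$$0<\tilde D_{\ell,i}(S)<2\tilde D_{\ell,i-1}(S).$$

**Lemma 9.** If $1\le i\le L$ and $e_{\ell,i}(S)>0$, then $i$ is regular for $(S,\ell)$.

*Proof.* Positivity follows from (9). If $\ell\not\equiv i\pmod c$, neither step decreases the hit count of $\tilde C_\ell$, so $\tilde D_{\ell,i}(S)\le\tilde D_{\ell,i-1}(S)$. If $\ell\equiv i\pmod c$, step 1 does not decrease that count, and (6) gives

$$0<e_{\ell,i}(S)\le2\tilde D_{\ell,i-1}(S)-\tilde D_{\ell,i}(S).\qquad∎$$

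**Lemma 10.** With probability $n^{-O(1)}$, all of the following hold:

$$D_{\ell,t_\ell+1}(O)\le0\quad\text{for all }\ell,\tag{10}$$

$$\sum_\ell\bigl(M_{\ell,t_\ell}(O)+\gamma^{t_\ell}D_{\ell,t_\ell}(O)_+\bigr)\le3\gamma W,\tag{11}$$

$$\sum_\ell\tilde M_{\ell,t_\ell}(O)\le9\gamma^cW.\tag{12}$$

*Proof.* Consider the modified process in which each use of Lemma 7 is conditioned on success, given the past. There are at most $2c$ such uses. So the probability of any event in the real process is at least $n^{-O(1)}$ times its probability in the modified one. We work in the modified process and omit the argument $O$.

At level $0$ and at each critical level $i$, we have $D_{\ell,i}\le e_{\ell,i-1}$ for all $\ell$. This gives (10).

At any other level $i$, every color with $t_\ell\ge i$ has $t_\ell>i$, and hence $D_{\ell,i}>0$ by (9). Using Lemma 6 at these levels, we get for every level $i$

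$$\mathbb E\sum_{\ell:\,t_\ell\ge i}(D_{\ell,i})_+\le\sum_\ell e_{\ell,i-1}.$$

By (8), the left side of (11) has expectation at most $\gamma W$.

Now let $0\le i<t_\ell$, and choose $j\equiv\ell\pmod c$ with $i-c<j\le i$. If $j\le0$, then $\tilde D_{\ell,i}\le m_\ell=e_{\ell,i-c}$. Otherwise $\tilde D_{\ell,i}\le\tilde D_{\ell,j}$. Since $j<t_\ell$, fewer than $m_\ell$ points of $\tilde C_\ell$ are within distance $11\cdot189\,\Gamma^{j-1}\le\Gamma^j$ of $O$. So (5) gives

$$\mathbb E\tilde D_{\ell,j}\le3e_{\ell,j-1}\le3e_{\ell,i-c}.$$

By (8), the left side of (12) has expectation at most $3\gamma^cW$.

Both left sides are nonnegative by (9). By Markov's inequality, (11) and (12) hold together with probability at least $1/3$. ∎

For the next two sections, fix a hierarchy satisfying (10)–(12).

## 5. Admissible solutions

**Checkpoints.** The sequence $\tilde M_{\ell,i}(O)$ increases for $0\le i\le t_\ell$. The *checkpoints* of color $\ell$ are $0$, $t_\ell$, and both $i$ and $i+1$ for every $0\le i<t_\ell$ with

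$$\lfloor c\tilde M_{\ell,i}(O)/W\rfloor\ne\lfloor c\tilde M_{\ell,i+1}(O)/W\rfloor .$$

By (12), there are at most $2c+18c\gamma^c=O(1)$ checkpoints in total, and we guess them. Consecutive checkpoints $a,b$ with $b\ge a+2$ satisfy

$$\tilde M_{\ell,b}(O)-\tilde M_{\ell,a}(O)\le W/c.\tag{13}$$

When the color is understood, $i^+$ denotes the least checkpoint that is at least $i$.

**Exact counters.** These are the following $O(1)$ functions of $S$:

- $\omega_1,\dots,\omega_q$;
- $M_{\ell,a}$ and $\tilde M_{\ell,a}$, for each color $\ell$ and each of its checkpoints $a$;
- $D_{\ell,t_\ell}$ and $D_{\ell,t_\ell+1}$, for each color $\ell$.

**Exit levels.** Let $h_\ell(S)$ be the least level in $\{1,\dots,t_\ell-1\}$ that is not regular for $(S,\ell)$. If there is none, let $h_\ell(S)=t_\ell$. The sequence $\tilde M_{\ell,i}(S)$ increases for $0\le i\le h_\ell(S)$. By Lemma 9, if $h_\ell(S)<t_\ell$ then $e_{\ell,h_\ell(S)}(S)=0$. In particular, $h_\ell(O)=t_\ell$.

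Put $\eta=W/(cL)$. Call $S$ *admissible* if it agrees with $O$ on all exact counters, satisfies $\omega_0(S)\le\omega_0(O)$, and satisfies for each $\ell$

$$\tilde M_{\ell,h}(S)\le\tilde M_{\ell,h^+}(O)+(L-h)\eta,\qquad\text{where }h=h_\ell(S).\tag{14}$$

The set $O$ is admissible. The last term of (14) supplies a fresh allowance of $\eta$ whenever the exit level drops. This will keep rounding errors from accumulating.

Every admissible $S$ also satisfies

$$\tilde M_{\ell,i}(S)\le\tilde M_{\ell,i^+}(O)+(L-h)\eta\qquad\text{for all }0\le i\le h=h_\ell(S).\tag{15}$$

Indeed, if $i^+\le h$, then $\tilde M_{\ell,i}(S)\le\tilde M_{\ell,i^+}(S)=\tilde M_{\ell,i^+}(O)$. Otherwise $i^+=h^+$, and (15) follows from $\tilde M_{\ell,i}(S)\le\tilde M_{\ell,h}(S)$ and (14).

**Lemma 11.** Every admissible $S$ is nonempty and has $\operatorname{cost}(S)\le4\gamma^2W$.

*Proof.* Fix a color and drop its subscript. By (9), (10) and the exact counters,

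$$e_{t+1}(S)=0,\qquad e_t(S)\le D_t(O)_+ .$$

In particular, $S$ is nonempty.

Let $s$ be the smaller of $t$ and the least $i\ge0$ with $e_i(S)=0$. Then $s\le h(S)$. For $i<s$, both $D_i(S)$ and $\tilde D_i(S)$ are at least $e_i(S)>0$. For $i\ge s$, the only deficit that can be nonzero is $e_t(S)$.

Let $a$ be the largest checkpoint with $a\le s$. Then

$$\sum_{0\le i<a}\gamma^ie_i(S)\le M_a(S)=M_a(O)\le M_t(O).$$

If $a<s$, then $a$ and $s^+$ are consecutive checkpoints with $s^+\ge a+2$. By (15) and (13),

$$\sum_{a\le i<s}\gamma^ie_i(S)\le\tilde M_s(S)-\tilde M_a(S)\le\tilde M_{s^+}(O)+L\eta-\tilde M_a(O)\le2W/c.$$

Summing over colors and using (11) gives $\Phi(S)\le n+3\gamma W+2W\le4\gamma W$. Now apply (7). ∎

## 6. Finding an admissible solution

No step of the hierarchy separates two facilities that share a cell. Hence the nonempty sets $Q\cap F$, over all cells $Q$ of all $\mathcal P_i$, form a laminar family. Extend this family to a binary tree whose leaves are the facilities. Let $F_v$ be the set of facilities below node $v$.

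Let $\varphi$ be any of the functions $D_{\ell,i},\tilde D_{\ell,i},M_{\ell,i},\tilde M_{\ell,i},\omega_i$. Then $\varphi(S)$ is a constant plus a linear combination of the indicators $\mathbf 1[S\cap F_u\ne\emptyset]$. For nonempty $X,Z\subseteq F_v$ and any $Y\subseteq F\setminus F_v$, it follows that

$$\varphi(Z\cup Y)-\varphi(X\cup Y)=\varphi(Z)-\varphi(X).\tag{16}$$

To check this for one indicator, note that $F_u$ is contained in $F_v$, is disjoint from it, or contains it. Apart from $\omega_0$, all these functions take integer values of size $n^{O(1)}$.

**Lemma 12 (pruning).** Given a family $\mathcal X$ of subsets of $F_v$, one can compute in time polynomial in $|\mathcal X|$ and the input size a subfamily $\mathcal X'$ with the following properties.

1. $|\mathcal X'|\le n^{O(1)}$, with a bound independent of $\mathcal X$.
2. If $X\in\mathcal X$, $Y\subseteq F\setminus F_v$, and $X\cup Y$ is admissible, then $Z\cup Y$ is admissible for some $Z\in\mathcal X'$.

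*Proof.* We define a decoder that selects a member of $\mathcal X$ from a short piece of advice. We then keep its outputs over all possible advice.

*The decoder.* The advice starts with a header. The header specifies levels $h_\ell\in\{0,\dots,t_\ell\}$, a value for each exact counter, and a value for each $\tilde M_{\ell,i}$ with $i\ge0$ and $|i-h_\ell|\le1$.

The decoder discards the empty set and all sets that do not have these values. It sets a pointer $p_\ell=1$ for each color. At any time, the *leader* is the surviving set of least $\omega_0$-weight, with ties broken in a fixed order.

The rest of the advice is a sequence of pairs $(\ell,\kappa)$ with $\kappa\in\mathbb Z$. On reading a pair, with current leader $Z$, the decoder increments $p_\ell$. It then retains only the sets $Z'$ with

$$\Bigl\lfloor\bigl(\tilde M_{\ell,p_\ell}(Z')-\tilde M_{\ell,p_\ell}(Z)\bigr)/\eta\Bigr\rfloor=\kappa .$$

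At the end it outputs the leader. If no set survives or a pointer exceeds $L$, it outputs nothing.

Run the decoder on all advice with at most $cL$ pairs and $\sum|\kappa|\le25\gamma^{c+1}cL$. Let $\mathcal X'$ consist of its outputs, together with $\emptyset$ if $\emptyset\in\mathcal X$.

There are $n^{O(1)}$ headers. Writing each $\kappa$ in unary encodes the sequence of pairs in $O(L)=O(\log n)$ bits. This proves the size and time bounds.

*Choosing the advice.* Let $S=X\cup Y$ be admissible. We may assume $X\ne\emptyset$. In the header, use $h_\ell=h_\ell(S)$ and the values taken by $X$. We append pairs while maintaining this invariant:

> $X$ survives, and every survivor $Z$ satisfies $|\tilde M_{\ell,i}(Z)-\tilde M_{\ell,i}(X)|\le\eta$ for all $\ell$ and all $0\le i\le p_\ell$.

The invariant holds initially, since $\tilde M_{\ell,0}=0$ and $\tilde M_{\ell,1}=m_\ell$ for every set.

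Let $Z$ be the current leader, let $S'=Z\cup Y$, and let $h'_\ell=h_\ell(S')$. If $S'$ is admissible, end the advice. Suppose it is not.

By (16), $S'$ agrees with $S$ on every function in the header, and $\omega_0(S')\le\omega_0(S)$. So $S'$ must violate (14) for some color $\ell$. Fix this color and drop its subscript.

If $h<t$, the header fixes $\tilde D_{h-1}$ and $\tilde D_h$, so level $h$ is not regular for $S'$ either. Thus $h'\le h$ in all cases. Moreover, $h'\ne h$: otherwise $\tilde M_h(S')=\tilde M_h(S)$ would give (14) for $S'$.

If $h'\le p$, then the invariant, (16) and (15) give

$$\tilde M_{h'}(S')\le\tilde M_{h'}(S)+\eta\le\tilde M_{(h')^+}(O)+(L-h+1)\eta .$$

Since $h'\le h-1$, this again gives (14) for $S'$. We conclude that

$$1\le p<h'<h .$$

Level $p$ is therefore regular for both $S$ and $S'$. Put

$$x=\gamma^{p-1}\tilde D_{p-1}(S)=\tilde M_p(S)-\tilde M_{p-1}(S)>0.$$

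By the invariant, the same quantity for $S'$ is at most $x+2\eta$. Regularity then places both $\gamma^p\tilde D_p(S)$ and $\gamma^p\tilde D_p(S')$ in the interval $(0,\,2\gamma(x+2\eta))$. Hence

$$|\tilde M_{p+1}(X)-\tilde M_{p+1}(Z)|\le\eta+2\gamma(x+2\eta).$$

Append the pair $(\ell,\kappa)$ with $\kappa=\lfloor(\tilde M_{p+1}(X)-\tilde M_{p+1}(Z))/\eta\rfloor$. This preserves the invariant, and

$$|\kappa|\le5\gamma+2\gamma x/\eta .$$

*Length of the advice.* Each combination of a color and a pointer value occurs at most once. So the process ends, with an admissible $S'$, after at most $cL$ pairs.

The numbers $x$ used along the way are distinct terms of the sums $\tilde M_{\ell,h_\ell}(S)$, all of whose terms are positive. By (14) and (12), they total at most $9\gamma^cW+W\le10\gamma^cW$. Therefore

$$\sum|\kappa|\le5\gamma cL+20\gamma^{c+1}cL\le25\gamma^{c+1}cL .$$

This advice was among those tried, so its final leader belongs to $\mathcal X'$. ∎

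**The dynamic program.** At the leaf $v$ for facility $f$, set $\mathcal X_v=\{\emptyset,\{f\}\}$. At a node $v$ with children $v_1,v_2$, obtain $\mathcal X_v$ by applying Lemma 12 to

$$\{X_1\cup X_2:\ X_1\in\mathcal X_{v_1},\ X_2\in\mathcal X_{v_2}\}.$$

All families have polynomial size, so this takes polynomial time.

Initialize all leaves first, and then process the internal nodes bottom-up. At every moment, some admissible $S$ has $S\cap F_v\in\mathcal X_v$ for every maximal processed node $v$. Initially $S=O$ works. When a node $v$ is processed, Lemma 12 replaces $S\cap F_v$ by a member of $\mathcal X_v$ and leaves the rest of $S$ unchanged. Thus the family at the root contains an admissible set.

## 7. Proofs of the theorems

**Proof of Theorem 2.** Let $\delta$ be the least positive client–facility distance, or $1$ if there is none. As values of $R$ before rescaling, try every positive client–facility distance, and also $\delta/(5\Gamma^2)$.

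For each choice of $R$, $W$ and the $t_\ell$, sample the hierarchy. For each choice of checkpoints, run the dynamic program and add the root family to the output list. There are polynomially many choices. By Lemma 10, polynomially many independent repetitions ensure that, with probability at least $1-2^{-n}$, some run has correct guesses and satisfies (10)–(12).

That run outputs an admissible $S$, which satisfies all the weight conditions. By Lemma 11 and (7),

$$\operatorname{cost}(S)\le4\gamma^2\bigl(R^z+2\operatorname{cost}(O)\bigr).$$

This inequality is unaffected by the rescaling.

If $\operatorname{cost}(O)>0$, use $R=\max_\ell\rho_\ell$. Then $R^z\le\operatorname{cost}(O)$, so $\operatorname{cost}(S)\le12\gamma^2\operatorname{cost}(O)$.

If $\operatorname{cost}(O)=0$, use $R=\delta/(5\Gamma^2)$. Then $\operatorname{cost}(S)<\delta^z$, so $\operatorname{cost}(S)=0$. ∎

Theorem 1 follows as explained in the introduction.

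**Proof of Theorem 3.** We use the following result [5, Theorem 4]. It rests on the exact-weight algorithm of Camerini, Galbiati and Maffioli [8], which is also the tool used in [6].

> Suppose each element $f$ of a represented linear matroid is assigned a subset $H_f$ of a finite universe. The universe carries a constant number of nonnegative integer weight functions given in unary, each with a requirement. Suppose there are an independent set $O$ and representatives $u_f\in H_f$ such that $\{u_f:f\in O\}$ meets all requirements. Then a randomized polynomial-time algorithm finds an independent set $S$ such that $\bigcup_{f\in S}H_f$ meets all requirements.

Guess the optimal radius $r$, and let $O$ be an optimal solution. Apply Lemma 7 to the partition of $F\sqcup C$ into singletons, with $T_\ell=C_\ell$. Take the resulting cells as the universe, weighted by their numbers of clients of each color. Let $H_f$ consist of the single cell containing $f$.

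With probability $n^{-O(1)}$, the set $O$ satisfies the hypothesis above. We then obtain an independent set whose cells contain at least $m_\ell$ clients of each color $\ell$. All these clients are within distance $189r$ of that set. Polynomially many repetitions give success with high probability. ∎

## References

1. A. Agrawal, T. Inamdar, S. Saurabh, J. Xue. Clustering what matters: optimal approximation for clustering with outliers. arXiv:2212.00696.
2. N. Ailon, M. Charikar, A. Newman. Aggregating inconsistent information: ranking and clustering. *J. ACM*, 2008.
3. M. Almanza, A. Epasto, A. Panconesi, G. Re. k-clustering with fair outliers. WSDM 2022.
4. G. Anegg, H. Angelidakis, A. Kurpisz, R. Zenklusen. A technique for obtaining true approximations for k-center with covering constraints. arXiv:2007.03946.
5. G. Anegg, L. Vargas Koch, R. Zenklusen. Techniques for generalized colorful k-center problems. arXiv:2207.02609.
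6. S. Bandyapadhyay, T. Inamdar, S. Pai, K. Varadarajan. A constant approximation for colorful k-center. ESA 2019; arXiv:1907.08906.
7. D. Blackwell. An analog of the minimax theorem for vector payoffs. *Pacific J. Math.*, 1956.
8. P. Camerini, G. Galbiati, F. Maffioli. Random pseudo-polynomial algorithms for exact matroid problems. *J. Algorithms*, 1992.
9. K. Chen. A constant factor approximation algorithm for k-median clustering with outliers. SODA 2008.
10. R. Dabas, S. Khuller, E. Rivkin. Serving clients fairly: on facility location and k-median with fair outliers. FORC 2026; earlier version arXiv:2508.02572.
11. A. Gupta, B. Moseley, R. Zhou. Structural iterative rounding for generalized k-median problems. arXiv:2009.00808.
12. T. Inamdar, K. Varadarajan. Non-uniform k-center and greedy clustering. arXiv:2111.06362.
13. X. Jia, K. Sheth, O. Svensson. Fair colorful k-center clustering. *Mathematical Programming*, 2022.
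14. R. Krishnaswamy, S. Li, S. Sandeep. Constant approximation for k-median and k-means with outliers via iterative rounding. STOC 2018; arXiv:1711.01323.
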